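\documentclass[11pt,a4paper,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{plain}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\newtheorem*{corD}{Corollary D}

\newcommand{\X}{\mathcal X}
\newcommand{\G}{\mathcal G}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\BB}{\mathbb B}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\bK}{\mathbf K}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\Index}{\operatorname{Index}}
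\newcommand{\ch}{\operatorname{ch}}

\title[The least regular rank]{The Least Rank of a Regular Bundle on an Orbifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\X$ be a smooth orbifold of dimension at most $2d$, possibly noncompact
and ineffective, whose stabilizer orders divide $N$. We prove that $\X$ has a
regular bundle of rank $N^d$ when $N$ is odd, and of rank
$2^{v_2((d-1)!)}N^d$ when $N$ is even. These ranks are optimal for all $d$ and
$N$. In odd dimensions we give a rank which, for each $N$, is optimal outside
an explicit finite set of dimensions; this set is empty if the odd part of $N$
is squarefree. The upper bounds come from applying exterior powers on the other
side of Poincar\'e duality, and the lower bounds from a bordism construction of
gerbes. It follows that the topological period--index conjecture holds for all
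spin$^c$ manifolds, and that the Antieau--Williams bound for finite complexes
is always attained.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

A complex vector bundle of constant positive rank on an orbifold $\X$ is
\emph{regular} if every stabilizer $G_x$ acts on its fibre by a multiple of
$\C[G_x]$. The frames of a regular bundle of rank $r$ present $\X$ as a
quotient of a manifold by $U(r)$. We ask for the least $r$ that can be
guaranteed from the dimension and the stabilizer orders. Orbifolds are smooth,
Hausdorff, second-countable, and without boundary. They need not be compact,
connected, orientable, or effective.

Fix $N\geq2$. Let $N'$ be the odd part of $N$, let $v_p$ be the $p$-adic
valuation, and put $(a)_N=\prod_{p\mid N}p^{v_p(a)}$. Set $r(0,N)=r(1,N)=N$
and, for $d\geq1$,
\begin{equation}\label{eq:rank}
\begin{aligned}
 r(2d,N)&=\begin{cases}N^d,&N\text{ odd},\\
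                 2^{v_2((d-1)!)}N^d,&N\text{ even},\end{cases}\\
 r(2d+1,N)&=\gcd(2,N)\,\gcd\bigl(N',(d-1)!\bigr)\,r(2d,N).
\end{aligned}
\end{equation}

\begin{thmA}
Let $\X$ be an orbifold of dimension at most $n$ whose stabilizer orders divide
$N$. Then $\X$ has a smooth Hermitian regular bundle of rank $r(n,N)$. If the
effective reduction of $\X$ is spin$^c$, for example if $\X$ is almost complex,
and $n\leq2d$ with $d\geq1$, then it has one of rank $N^d$.
\end{thmA}

Call an odd prime $p$ \emph{exceptional} for $(n,N)$ if
\[
 n=2d+1,\qquad a=v_p(N)\geq2,\qquad 2p<d<p^a+p^{a-1}.
\]

\begin{thmB}
For every $n$ and $N$ there is a closed $n$-orbifold, with cyclic stabilizers
of prime-power orders dividing $N$, on which the rank $r$ of every regular
bundle satisfies
\[
 v_p(r)\geq v_p\bigl(r(n,N)\bigr)
 \qquad\text{for every prime $p$ that is not exceptional.}
\]
At an exceptional prime, $v_p(r)\geq ad+m$ whenever $m\geq1$ and
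$p^m+p^{m-1}\leq d$. For every $d\geq1$ there is also a $\mu_N$-gerbe over a
closed spin $2d$-manifold on which every regular rank is divisible by $N^d$.
\end{thmB}

\begin{corC}
Let $B\geq2$ and $L=\operatorname{lcm}(1,\ldots,B)$. Every orbifold with
$\dim\X\leq n$ and $|G_x|\leq B$ has a regular bundle of rank $r(n,L)$, and is
the quotient of a manifold by a locally free action of $U(r(n,L))$. No smaller
bound on the regular rank holds if $n$ is even, if $n\leq14$, if $n\geq3B$, or
if $B\leq8$.
\end{corC}

Thus the least rank is determined in every even dimension, and for each $B$ in
all but finitely many odd dimensions. We do not determine the exponent of an
exceptional prime; see Remark~\ref{rem:open}.

For a torsion class $\alpha\in H^3(M;\Z)$ on a connected space, the period
$\per(\alpha)$ is its order, and the index $\ind(\alpha)$ is the greatest
common divisor of the ranks of $\alpha$-twisted bundles.

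\begin{corD}
Let $d\geq2$ and $N\geq2$.
\begin{enumerate}[label=(\roman*)]
\item On a connected spin$^c$ manifold of dimension at most $2d$, every class
of period $N$ has index dividing $N^{d-1}$. Equality occurs on a closed spin
$2d$-manifold.
\item Some finite complex of dimension $2d-1$ carries a class of period $N$ and
index exactly $N^{d-1}((d-1)!)_N$.
\end{enumerate}
\end{corD}

Regular bundles were constructed by L\"uck and Oliver for proper actions of
discrete groups \cite[Corollary~2.7]{LO}, and by Pardon for orbispaces
\cite[Theorem~1.1]{Pardon}. With $t=t(n)=\max\{0,\lfloor(n-1)/2\rfloor\}$,
Becerra and Lupercio obtained the explicit rank
$L\prod_{s=1}^t((1+L)^s-1)$ in \cite[Theorem~A]{BLI}. In
\cite[\S1.1]{BLII} they lowered it, for all paracompact orbispaces, to
\begin{equation}\label{eq:BL}
 N^{t+1}(t!)_N\quad(N\not\equiv2\bmod4),\qquad
 2^{\lfloor t/2\rfloor}N^{t+1}(t!)_N\quad(N\equiv2\bmod4).
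\end{equation}
(Their formula is finer when the exponents are smaller than the orders.) For
$N=2$ they removed the factor $2^{\lfloor t/2\rfloor}$, and found sharp bounds
in dimensions at most six \cite[\S1.3]{BLII}. For fixed $B\geq3$ and $N=L$,
the ratio of \eqref{eq:BL} to \eqref{eq:rank} grows exponentially with $n$. For
$B=3$ the first values are
\[
\begin{array}{c|rrrrrr}
 n&3&4&5&6&7&8\\ \hline
 \text{\cite{BLI}}&36&36&1728&1728&590976&590976\\
 \text{\cite{BLII}}&36&36&864&864&15552&15552\\
 r(n,6)&12&36&72&432&864&2592
\end{array}
\]
We also show that $N^{t+1}(t!)_N$ is the exact bound for paracompact
orbispaces, for all $n$ and $N$ (Theorem~\ref{thm:cellular} and
Proposition~\ref{prop:skeleton}). So no argument valid for all orbispaces can
give Theorem~A.

The divisibility in Corollary~D(i) is the topological period--index conjecture
for spin$^c$ manifolds. Crowley and Grant proved it in dimension six, and showed
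that it fails there without the spin$^c$ condition \cite{CG}. Crowley and Gu
proved it for closed oriented manifolds of dimension at most $2p+2$ and periods
with no prime factor below the odd prime $p$ \cite{CGu}. Dimension eight is
studied in \cite{CGH}. The number in Corollary~D(ii) is the upper bound of
Antieau and Williams for complexes of dimension at most $2d$
\cite[Theorem~A]{AW}, so their Conjecture~C follows. The range of dimensions and
periods just mentioned is treated in \cite{CGu}. For periods divisible by four
in dimension eight, our lower bounds contradict statements in \cite{Gu,CGH};
Remark~\ref{rem:Gu} gives an elementary check.

The proof of Theorem~A rests on the fact that the ranks of virtual regular
bundles form an ideal, so different constructions can serve different primes.
The cellular method of \cite{BLI,BLII}, with two refinements, gives the right
power of two. For odd primes we use Poincar\'e duality, which enters
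\cite{CG,CGH,CGu} through linking forms. Here it turns a virtual bundle into an
integer-valued homomorphism on compactly supported $K$-theory. The homomorphism
$y\mapsto\int\psi^Ny$ corresponds to a regular class. On the classes that
determine the fibres, Newton's identity shows that it is divisible by the order
of the generic stabilizer. Dividing gives the rank $N^d$.

For Theorem~B we construct a manifold containing a submanifold of codimension
one or two on which the index theorem applies to twisted bundles. A bordism
argument removes every term of the index formula except the one containing the
rank. The denominator of that term is the lower bound.

\section{Regular classes and cells}\label{sec:cells}

All stabilizer orders in Sections~\ref{sec:cells} and~\ref{sec:duality} divide
$N$. Call an orbispace \emph{cellular} if it has the form $\X=[Y/\Gamma]$, where
$\Gamma$ is a compact Lie group and $Y$ is a $\Gamma$-CW complex with one cell
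$\Gamma/G_\sigma\times\sigma$ for each simplex of a locally finite,
finite-dimensional triangulation of the coarse space $|\X|$. Write $\X^j$ for
the skeleta. An orbifold of bounded dimension is cellular, with $Y$ a smooth
$\Gamma$-manifold, by \cite[Corollary~B and Theorem~2.1]{BLI}. A locally finite,
finite-dimensional complex of groups is cellular too: take the frames of the
bundle in \cite[Theorem~1.1]{Pardon}.

Let $K^0(\X)=[Y,\BB]^\Gamma$ be representable equivariant $K$-theory. For finite
$H\subset\Gamma$, the space $\BB^H$ is a product of copies of $\Z\times BU$
indexed by the irreducible representations of $H$. Hence
$\pi_{2s}\BB^H=R(H)$, and the odd homotopy groups vanish. Integral combinations
of Adams operations are represented by based equivariant self-maps of $\BB$.
The operation $\psi^m$ acts on $\pi_{2s}\BB^H$ as $m^s\psi^m$, where
$(\psi^m\chi)(g)=\chi(g^m)$.

A class is \emph{regular of rank $r$} if each of its fibre characters equals $r$
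at the identity and zero elsewhere. It suffices to check this at the vertices.
The ranks of regular classes form an ideal $I(\X)\subset\Z$. The following is
the standard stable-range argument; compare \cite[Lemma~3.1]{BLI}.

\begin{lemma}[Realization]\label{lem:realization}
Let $\X$ be cellular of dimension at most $n$. If $r\in I(\X)$ is positive and
$2r/N\geq n-1$, then $\X$ has a regular bundle of rank $r$.
\end{lemma}

\begin{proof}
Lift the regular class, cell by cell, through the map $B_\Gamma U(r)\to\BB$ from
the classifying space of equivariant bundles of rank $r$. Over the relevant
component of $\BB^H$, the map on fixed points is
$\prod_\rho BU(m_\rho)\to\prod_\rho BU$, with $m_\rho=r\dim\rho/|H|\geq r/N$.
It is $n$-connected because $2m_\rho+1\geq n$.
\end{proof}

\subsection{The bound for orbispaces}

\begin{theorem}\label{thm:cellular}
A paracompact orbispace of dimension at most $n$, with stabilizer orders
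dividing $N$, has a regular bundle of rank $N^{t+1}(t!)_N$, where $t=t(n)$.
\end{theorem}

\begin{proof}
For $N\not\equiv2\bmod4$ and for $N=2$, this is the result of \cite{BLII} quoted
in the introduction. Let $N=2N'$. As in that paper,
\cite[Proposition~4.9]{Pardon} gives a representable map to a locally finite
complex of groups of dimension at most $n$, whose groups embed in the original
stabilizers. Regular bundles pull back along it, so we may assume that $\X$ is
cellular. We construct a regular class as a product of two factors.

Let $\operatorname{sgn}_G=\det\C[G]$. If $|G|$ divides $N$, this character is
$-1$ on every involution, and it restricts to $\operatorname{sgn}_H$ on every
subgroup $H$. Euclidean real line bundles on $\X$ with fibres
$\operatorname{sgn}_{G_x}$ therefore exist locally over $|\X|$. They are locally
isometric, uniquely up to sign. The resulting sign cocycle defines a
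$\mu_2$-gerbe $\G$ over $|\X|$, and the local line bundles define a map
$\X\to\G$ inducing $\operatorname{sgn}$ on stabilizers. By the case $N=2$,
the gerbe has a regular bundle of rank $2^{t+1}(t!)_2$. Its pullback $E_1$ has
fibre characters that vanish on involutions.

Let $\chi_G$ be $N'$ times the indicator function of $\{g:g^2=1\}$. This is a
virtual character. That is clear for odd $|G|$. If $|G|=2h$, all involutions are
conjugate, with centralizers of order $2c$ for some $c\mid h$. Induce from a
subgroup of order two the virtual character with values $1$ and $h/c$. The
result is $h$ times the indicator function, and $h\mid N'$.

The $\chi_G$ are compatible with restriction, so they are the fibres of a class
on $\X^2$. Put $m=1+N'$. Then $m$ is even, $m^2\equiv m\bmod N$, and
$\psi^m\chi_G=\chi_G$. For $s\geq1$, the operation $m^s\psi^m-\psi^{m^2}$ kills
$\pi_{2s}\BB^G$ and multiplies $\chi_G$ by the odd number $m^s-1$. Applied to a
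class on $\X^{2s}$, it gives a class that extends over $\X^{2s+2}$. By
induction there is $E_2\in K^0(\X)$ whose fibres are a fixed odd multiple of
the $\chi_{G_x}$.

The product $E_1E_2$ is regular, and its rank is an odd multiple of
$2^{t+1}(t!)_2$. Together with \eqref{eq:BL}, this gives
$N^{t+1}(t!)_N\in I(\X)$. Lemma~\ref{lem:realization} applies, since
$2^{t+1}\geq2t+1\geq n-1$.
\end{proof}

\subsection{Top cells in odd dimension}

\begin{proposition}\label{prop:top}
If $\X$ is an orbifold of pure dimension $2d+1\geq3$, then
$2I(\X^{2d})\subset I(\X)$.
\end{proposition}

\begin{proof}
Let $C^j=\prod_{\dim\sigma=j}R(G_\sigma)$, and let $Q$ be the cokernel of the
coboundary $C^{2d}\to C^{2d+1}$. A class $E$ on $\X^{2d}$ has an obstruction
cochain $o(E)\in C^{2d+1}$, additive in $E$. Its image in $Q$ is zero exactly
when $E|_{\X^{2d-1}}$ extends to $\X$. We show that this image is torsion, and
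that all torsion in $Q$ is killed by two.

Put $m=1+N$, so that $\psi^m$ fixes every $R(G_\sigma)$. If a class vanishes on
$\X^{2s-1}$, its image under $\psi^m-m^s$ vanishes on $\X^{2s+1}$. Apply these
operations to $E$ for $s=0,\ldots,d-1$. The result vanishes on $\X^{2d-1}$, and
its obstruction cochain is $\prod_{s<d}(m^d-m^s)\,o(E)$. Hence $o(E)$ is torsion
in $Q$.

In a chart, a lift of a $2d$-simplex $\tau$ is a face of exactly two top
simplices. Either $G_\tau$ preserves both, and both have group $G_\tau$, or it
exchanges them, and their common image has a group of index two in $G_\tau$. An
irreducible representation restricts to a subgroup of index two as one
irreducible or as a sum of two distinct ones. So the coboundary of a pair
$(\tau,\rho)$, with $\rho$ irreducible, is $\pm v$ or $\pm v\pm v'$, where
$v,v'$ are such pairs in the top dimension.

Regard the latter pairs as the vertices of a locally finite graph, and the
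former as its edges and half-edges. Then $Q$ is a product over the components of
this graph. A finite component contributes a cyclic group, generated by any
vertex $v$, with relations among $v=0$ and $2v=0$. An infinite component
contributes zero. Indeed, choose a rooted spanning tree and solve the coboundary
equation using only its edges. The values on edges leading to finite subtrees
are determined from the leaves inward. Every remaining vertex has an outgoing
edge leading to an infinite subtree, and its equation can be solved using that
edge, from the root outward. Thus $Q$ is a product of copies of $\Z$ and $\Z/2$.
\end{proof}

\section{Duality and exterior powers}\label{sec:duality}

Let $\X=[Y/\Gamma]$ be a connected orbifold, with $Y$ a smooth
$\Gamma$-manifold. Its tangent bundle $T\X$ is given by the vectors orthogonal
to the orbits. Write $K_c^*$ for $\Gamma$-equivariant $K$-theory with compact
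supports. These groups are countable, and we use extension by zero from open
suborbifolds without further notation.

A \emph{linear chart} is an open suborbifold $U=[V/H]$ given by a tube
$\Gamma\times_HV\subset Y$, where $V$ is an orthogonal representation of the
finite group $H$. Since $TV=V\otimes\C$, the Thom isomorphism gives
$K_c^0(TU)=R(H)\,b_V$ and $K_c^1(TU)=0$, where $b_V$ is the Thom class. There
is a homomorphism $\Index:K_c^0(T\X)\to\Z$ such that, in every linear chart,
\begin{equation}\label{eq:index}
 \Index(\rho\,b_V)=\dim\rho^H\qquad(\rho\in R(H)).
\end{equation}
It is the multiplicity of the trivial representation in Atiyah's index of a
transversally elliptic symbol. Formula \eqref{eq:index} follows from the
excision and induction properties of that index \cite[Lectures~3--4]{Atiyah},
since $b_V$ has $H$-index one.

\subsection{Classes from homomorphisms}

The next lemma is a form of Poincar\'e duality in $K$-theory; compare
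\cite{Kasparov}. We prove the version needed here.

\begin{lemma}[Duality]\label{lem:duality}
For every homomorphism $\phi:K_c^0(T\X)\to\Z$ there is $E\in K^0(\X)$ with
$\phi(z)=\Index(Ez)$ for all $z$.
\end{lemma}

\begin{proof}
For open $U\subset\X$, let $\bK(U)$ and $\bK_c(TU)$ be the $KU$-module spectra
whose homotopy groups are $K^{-*}(U)$ and $K_c^{-*}(TU)$. The first is a sheaf
of ring spectra on $|\X|$ and acts on the second. The second is covariant in
$U$, satisfies Mayer--Vietoris, and takes filtered unions to colimits. Hence
\[
 \mathbf D(U)=F_{KU}\bigl(\bK_c(TU),KU\bigr)
\]
is a sheaf of $\bK$-modules. The universal coefficient sequence for
$KU$-modules shows that
\begin{equation}\label{eq:uct}
 \pi_0\mathbf D(\X)\longrightarrow\operatorname{Hom}(K_c^0(T\X),\Z)
\end{equation}
is onto. Choose a preimage of $\Index$. Multiplication by this section is a map
of sheaves $\bK\to\mathbf D$.

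On a linear chart, both sides have homotopy in even degrees only. By
\eqref{eq:index}, the map there is the isomorphism
$R(H)\to\operatorname{Hom}(R(H),\Z)$ given by the pairing
$\dim(\rho\otimes\rho')^H$. Linear charts form a basis of the topology, so the
map is an equivalence on stalks. Since $|\X|$ is metrizable of finite covering
dimension, it is an equivalence of sheaves \cite[\S\S7.2.1, 7.2.3]{Lurie}. The
surjectivity of \eqref{eq:uct} now gives $E$.
\end{proof}

\subsection{Division by the generic stabilizer}

In a linear chart $[V/H]$, let $H_0$ be the kernel of the action on $V$. Its
order $k$ is the same in all charts, by connectedness.

Suppose that $\X$ is oriented of dimension $2d\geq2$. A \emph{symbol of degree
$q$} will mean a map $S^+\to S^-$ over $T\X$, between bundles pulled back from
$\X$, with three properties: it is invertible off the zero section; the groups
$H_0$ act trivially on $S^\pm$; and on each tangent space its nonequivariant
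class is $q$ times the Bott generator. Up to sign, the signature symbol has
degree $2^d$. The Dirac symbol of a spin$^c$ structure on the effective
reduction has degree one.

\begin{theorem}\label{thm:duality}
If $\X$ is connected and oriented of dimension $2d\geq2$, and has a symbol $s$
of degree $q$, then $q^2N^d\in I(\X)$.
\end{theorem}

\begin{proof}
All signs written $\pm$ in this proof depend only on $d$. For $y\in K_c^0(\X)$
put $\int y=\Index(ys)$. Let
\[
 \theta:K_c^0(T\X)\longrightarrow K_c^0(T\X\oplus T\X)\cong K_c^0(\X)
\]
be the product with $s$, followed by the inverse Thom isomorphism of
$T\X\otimes\C$. In a linear chart $[V/H]$, let $\beta\in K_c^0(V)$ be the
generator given by the orientation. For $w\in K^0_{H,c}(V)$, write
$\deg(w)\beta$ for its nonequivariant class. The map $\theta$ commutes with
extension by zero, and
\begin{equation}\label{eq:degree}
 \deg\theta(\rho\,b_V)=\pm q\dim\rho.
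\end{equation}

We first divide $\int\psi^k$ by $k$ on a direct summand. Let
$J\subset K_c^0(\X)$ consist of the classes whose fibre characters vanish on the
groups $H_0$. By connectedness, $J$ is the kernel of a single restriction map to
some $R(H_0)$. It is therefore a $\lambda$-ideal with free quotient. Put
\[
 J_0=\Bigl\{u\in J:\ \int\psi^j(u)\,y=0
        \text{ for all $j\geq1$ and $y\in J$}\Bigr\}.
\]
The countable group $J/J_0$ embeds in a countable product of copies of $\Z$, so
it is free by Specker's theorem \cite{Specker}. Hence $J_0$ is a direct summand
of $K_c^0(\X)$. For $u\in J_0$, integrate Newton's identity
\[
 \psi^ku+\sum_{i=1}^{k-1}(-1)^i\lambda^i(u)\,\psi^{k-i}(u)
        +(-1)^kk\,\lambda^ku=0.
\]
The middle terms contribute zero, so $k$ divides $\int\psi^ku$. There is thus a
homomorphism $f:K_c^0(\X)\to\Z$ with
\begin{equation}\label{eq:f}
 f(u)=\frac1k\int\psi^ku\qquad(u\in J_0).
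\end{equation}

Put $e=N/k$. We claim that every $w\in K^0_{H,c}(V)$ satisfies
\begin{equation}\label{eq:claim}
 \psi^ew\in J_0,\qquad
 \int\psi^Nw=\pm\frac{qkN^d}{|H|}\deg w.
\end{equation}
For $h\in H$, decompose $w|_{V^h}=\sum_\zeta w_\zeta$ by the eigenvalues of $h$,
and put
\[
 \ch_h(w)=\sum_\zeta\zeta\ch(w_\zeta)\in H_c^{\mathrm{ev}}(V^h;\C).
\]
A class is torsion if all its $\ch_h$ vanish \cite[Theorem~2]{AS}. In degree
$2i$, the definition gives
\begin{equation}\label{eq:characters}
 \ch_h(\psi^jw)=j^i\ch_{h^j}(w)|_{V^h}.
\end{equation}
Suppose $e\mid j$. Then $h^j\in H_0$, because $[H:H_0]$ divides $e$. So
$\ch_{h^j}(w)$ lies in $H_c^{2d}(V;\C)$, and \eqref{eq:characters} is zero
unless $V^h=V$, that is, unless $h\in H_0$. Multiplication by $y\in J$
multiplies $\ch_h$ by the value at $h$ of the fibre character of $y$ at the
centre. This value is zero on $H_0$. Hence $\psi^j(w)y$ is torsion. Also
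$w\in J$, since $w$ has compact support in the connected noncompact space
$V=V^{H_0}$. This proves $\psi^ew\in J_0$.

For $j=N$ and $h\in H_0$, formula \eqref{eq:characters} gives
$\ch_h(\psi^Nw)=N^d\deg(w)\ch(\beta)$. Choose a small ball in $V$ whose
$H/H_0$-translates are disjoint. Let $\omega\in K^0_{H,c}(V)$ be induced from
the Bott class of this ball, with trivial $H_0$-action. As $H$ preserves the
orientation, $\ch_h(\omega)$ equals $[H:H_0]\ch(\beta)$ for $h\in H_0$, and it
is zero otherwise. Thus, rationally,
\[
 \psi^Nw=\frac{kN^d\deg w}{|H|}\,\omega.
\]
Formula \eqref{eq:index}, in the chart given by the small ball, shows that
$\int\omega=\pm q$. This proves \eqref{eq:claim}.

Finally put $\phi=f\circ\psi^e\circ\theta$, and take $E$ from
Lemma~\ref{lem:duality}. Let $x$ be the centre of $[V/H]$. By \eqref{eq:index},
\eqref{eq:degree}, \eqref{eq:f}, and \eqref{eq:claim},
\[
 \dim(E_x\otimes\rho)^H=\phi(\rho\,b_V)=\pm\frac{q^2N^d}{|H|}\dim\rho
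\]
for every irreducible $\rho$. Hence $\pm E$ is regular of rank $q^2N^d$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Work on one component at a time. A bundle on $\X\times\mathbb R$ restricts to
$\X$, so we may raise the dimension when needed. By
\cite[Proposition~4.1]{BLI}, a continuous bundle is isomorphic to a smooth
Hermitian one. For $n\leq1$, use Theorem~\ref{thm:cellular}. For
$n\in\{2d,2d+1\}$ with $d\geq1$, Lemma~\ref{lem:realization} applies to every
$r\geq N^d$ in $I(\X)$, because $2^d\geq2d$. The spin$^c$ assertion therefore
follows from Theorem~\ref{thm:duality} with $q=1$.

Let $\dim\X=2d$. The signature symbol gives a regular bundle of rank $4^dN^d$ on
the orientation double cover. Its direct image on $\X$ is regular, since
induction preserves regular representations. With Theorem~\ref{thm:cellular},
we find that $I(\X)$ contains
\[
 2^{2d+1}N^d\qquad\text{and}\qquad N^d((d-1)!)_N.
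\]
Their greatest common divisor divides $r(2d,N)$.

Let $\dim\X=2d+1$. Apply the preceding paragraph to $\X\times\mathbb R$, and
apply Theorem~\ref{thm:cellular} to $\X^{2d}$ followed by
Proposition~\ref{prop:top}. Then $I(\X)$ contains
\[
 2^{2d+3}N^{d+1},\qquad N^{d+1}(d!)_N,\qquad 2N^d((d-1)!)_N.
\]
Their greatest common divisor divides $r(2d+1,N)$. At odd primes this follows
from the first and third numbers. At two it follows from the third if $N$ is
even, and from the second if $N$ is odd.
\end{proof}

\section{Gerbes of large index}\label{sec:gerbes}

A class $\xi\in H^2(M;\Z/N)$ defines a banded $\mu_N$-gerbe over $M$. This is a
closed orbifold when $M$ is a closed manifold. A \emph{$\xi$-twisted bundle} is
a bundle on the gerbe on which $\mu_N$ acts by its standard character. It is the
same as a bundle twisted by the Bockstein of $\xi$ in $H^3(M;\Z)$. A regular
bundle of rank $r$ has a $\xi$-twisted summand of rank $r/N$.

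Twists add under tensor product. The gerbe has the rational cohomology of $M$,
so twisted bundles have natural, multiplicative Chern characters in
$H^*(M;\Q)$. If $\xi$ is the reduction of an integral class $x$, there is a
$\xi$-twisted line bundle $\ell$ with $\ch(\ell)=e^{x/N}$. We bound ranks by the
denominators of twisted Chern characters, a principle also used in the Hodge
theory of the index; see \cite{Hotchkiss}. Write $K_N=K(\Z/N,2)$, and let
$\pi:\CP^\infty\to K_N$ be reduction modulo $N$.

\begin{proposition}\label{prop:skeleton}
Let $M$ be the $n$-skeleton of a model of $K_N$ of finite type, with $n\geq3$,
and let $\xi$ be the fundamental class. The rank of every $\xi$-twisted bundle
is divisible by $N^t(t!)_N$, where $t=t(n)$. In particular,
Theorem~\ref{thm:cellular} is sharp.
\end{proposition}

\begin{proof}
Let $E$ be twisted of rank $u$. Since $H^i(M;\Q)=0$ for $0<i\leq2t$, we have
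$\ch(E)=u$ through degree $2t$. Deform $\pi|_{\CP^t}$ into $M$. Then
$E|_{\CP^t}\otimes\ell^{-1}$ is an ordinary bundle with Chern character
$u(1+\gamma)^{-1/N}$, where $\gamma=e^x-1$. The Chern characters on $\CP^t$ form
the ring $\Z[\gamma]/(\gamma^{t+1})$. Hence
\[
 u\binom{-1/N}{t}=\pm\frac{u}{N^t\,t!}\prod_{j=0}^{t-1}(1+jN)
\]
is an integer. The last product is prime to $N$.
\end{proof}

\begin{remark}\label{rem:Gu}
For $N=4$ and $n=8$, the proposition makes every rank divisible by $128$,
whereas \cite[Theorem~1.3]{Gu} states that the index is $64$. The bound for
periods divisible by four in \cite{CGH} is deduced from that statement. As a
check, a twisted class of rank $64$ would give a class on $\CP^3$ with total
Chern class
\[
 (1-x/4)^{64}=1-16x+126x^2-651x^3.
\]
This violates $\operatorname{Sq}^2c_2=c_1c_2+c_3$ modulo two. We use no result
of \cite{Gu,CGH}.
\end{remark}

\subsection{Closed manifolds from bordism}

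Let $F$ be a closed oriented manifold of dimension $2t$, and let
$x\in H^2(F;\Z)$. Call $(F,x)$ \emph{primitive} if $\int_Fx^jp_I=0$ for all
$j\geq0$ and all Pontryagin monomials $p_I$ of positive degree. Put
\[
 \tau(F,x)=\int_Fe^{x/N}=\frac1{N^t\,t!}\int_Fx^t,
\]
and let $[F,x]\in\Omega_{2t}(K_N)$ be the oriented bordism class given by
$x\bmod N$. Products $(F\times F',x+x')$ of primitive pairs are primitive. Both
$\tau$ and the bordism class are multiplicative, the latter for the Pontryagin
product.

\begin{proposition}\label{prop:bordism}
Let $(F,x)$ be primitive of dimension $2t\geq2$. Suppose that $n=2t+2$, or that
$n=2t+1$ and $2[F,x]=0$. There are a closed connected $n$-manifold $M$ and
$\xi\in H^2(M;\Z/N)$ such that the rank $u$ of every $\xi$-twisted bundle
satisfies
\[
 v_p\bigl(u\,\tau(F,x)\bigr)\geq0\qquad\text{for all primes }p\mid N.
\]
If $n=2t+2$ and $F$ is spin, then $M$ can be chosen spin.
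\end{proposition}

\begin{proof}
Put $c=n-2t\in\{1,2\}$ and
\[
 Y=K_N\cup_{\CP^\infty\times S^{c-1}}(\CP^\infty\times D^c),
\]
attached by projection followed by $\pi$. The same formula extends to a
retraction $Y\to K_N$, which we regard as a class $\eta\in H^2(Y;\Z/N)$. For
$c=2$, the space $Y$ is simply connected, and we let $w$ be the trivial
character. For $c=1$, let $w$ be the nontrivial sign character of $\pi_1Y=\Z$.
Let $\Omega_n(Y;w)$ be the bordism group of maps $f:M\to Y$ from closed
manifolds, with an identification of the orientation system of $M$ with
$f^*\Z^w$.

Let $\zeta_j\in H^{2j+c}(Y;\Q^w)$ be the image of the $j$th power of the
generator of $H^2(\CP^\infty)$ times the Thom class of $D^c$. Since $K_N$ is
rationally acyclic, the $\zeta_j$ span $H^*(Y;\Q^w)$, together with $1$ when
$c=2$. When $c=1$, the coboundary $H^0(K_N;\Q)\to H^1(Y,K_N;\Q^w)$ is
multiplication by $\pm2$, so $\zeta_0=0$.

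If $f$ is transverse to $\CP^\infty\times0$, the inverse image $F_f$ is an
oriented $2t$-manifold with trivial normal bundle. It carries an integral class
$x_f$ reducing to $f^*\eta|_{F_f}$, and
\begin{equation}\label{eq:gysin}
 \int_Ma\,f^*\zeta_j=\int_{F_f}a\,x_f^{\,j}
 \qquad(a\in H^{\mathrm{ev}}(M;\Q)).
\end{equation}
There is a class $z\in\Omega_n(Y;w)$ represented by a map with
$(F_f,x_f)=(F,x)$. For $c=2$, take $F\times S^2$ and map one half to
$\CP^\infty\times D^2$ and the other to $K_N$. For $c=1$, take an oriented
manifold over $K_N$ with boundary $F\sqcup F$, and join the two copies by
$F\times D^1$.

Rational bordism classes are determined by the numbers $\int_Mp_I\,f^*\zeta$,
with $\zeta\in H^*(Y;\Q^w)$ and $p_I$ any Pontryagin monomial. By
\eqref{eq:gysin} and primitivity, all of these vanish on $z$ except possibly
$\int_Mf^*\zeta_t=\int_Fx^t$. There is also a map $S^n\to Y$ on which $\zeta_t$
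is nonzero. For $c=2$, the collapse $Y\to\Sigma^2\CP^\infty_+$ is a rational
equivalence, and the reduced rational homology of a simply connected suspension
is spherical. For $c=1$, apply the same argument to the double mapping cylinder
$K_N\cup(\CP^\infty\times D^1)\cup K_N$. It is rationally equivalent to
$\Sigma\CP^\infty$, and its map to $Y$ pulls $\zeta_t$ back nontrivially. Thus
$z$ is rationally a multiple of the class of a sphere.

Let $\widetilde Y\to Y$ be the fibration classifying trivializations of the
classes $\zeta_j$ with $2\leq2j+c<n$. Its fibre is a product of spaces
$K(\Q,i)$ with $i\geq1$, so it is acyclic modulo every prime. The groups
$H_*(Y,\widetilde Y;\Z^w)$ are therefore rational vector spaces. By the
Atiyah--Hirzebruch spectral sequence, so is $\Omega_n(Y,\widetilde Y;w)$. The
sphere lifts to $\widetilde Y$, so the image of $z$ in this group is torsion,
and hence zero. We can therefore represent $z$ by a map $f:M\to Y$ that lifts to
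$\widetilde Y$. After connected sums, $M$ is connected. Now $f^*\zeta_j=0$ for
all $j<t$, and \eqref{eq:gysin} gives
\begin{equation}\label{eq:oneterm}
 \int_{F_f}a\,e^{-x_f/N}=(-1)^ta_0\,\tau(F,x)
\end{equation}
for every $a\in H^{\mathrm{ev}}(M;\Q)$ with constant term $a_0$.

If $N$ is even, put $\xi=f^*\eta+(N/2)w_2(M)$. Let $E$ be $\xi$-twisted of rank
$u$, and put $E'=E|_{F_f}\otimes\ell^{-1}$, with $\ell$ associated to $x_f$.
Then $E'$ has the same twist $(N/2)w_2(F_f)$ as the locally defined spinor
bundle of $F_f$. Their tensor product is an ordinary Clifford module. The index
theorem for Clifford modules \cite[\S4.1]{BGV} shows that
$\int_{F_f}\widehat A(F_f)\ch(E')$ is an integer. By \eqref{eq:oneterm} with
$a=\widehat A(M)\ch(E)$, it equals $\pm u\,\tau(F,x)$.

If $N$ is odd, put $\xi=f^*\eta$. Then $E'$ is an ordinary bundle. By
\eqref{eq:oneterm}, the signature operator of $F_f$ twisted by $E'$ has index
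$\pm2^tu\,\tau(F,x)$, which again gives the assertion. If $c=2$ and $F$ is spin,
the whole argument applies with spin bordism in place of oriented bordism.
\end{proof}

\subsection{Primitive pairs}

Let $y$ generate $H^2(S^2;\Z)$. The pair $(S^2,y)$ is primitive, with
$\tau=1/N$. Its class $b=[S^2,y]\in\Omega_2(K_N)=\Z/N$ is a generator. At the
prime two there are pairs with larger denominators than its powers.

\begin{lemma}\label{lem:two}
For every $t\geq0$ there is a primitive pair $(Z_t,x)$ of dimension $2t$ with
$\int_{Z_t}x^t$ odd.
\end{lemma}

\begin{proof}
The spectrum $MSO_{(2)}$ is a wedge of Eilenberg--Mac\,Lane spectra; see
\cite{Taylor}. So there is a map $H\Z_{(2)}\to MSO_{(2)}$ inducing the identity
on $\pi_0$. Rationally it is the unit map from the sphere spectrum. The image of
$[\CP^t]\in H_{2t}(\CP^\infty)$ in $\Omega_{2t}(\CP^\infty)_{(2)}$ is therefore
rationally a framed class, with $\int x^t=1$. An odd multiple of it is
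represented by the required pair.
\end{proof}

In odd dimensions we need powers of $b$ that bound. The exponent below is
Clauwens's nilpotence exponent for torsion in $\lambda$-rings \cite{Clauwens}.
We include the algebra because we also need the cases $m<a$.

\begin{lemma}\label{lem:nilpotence}
If $N=p^a$ and $1\leq m\leq a$, then $p^{a-m}b^{\,p^m+p^{m-1}}=0$ in
$\Omega_*(K_N)$.
\end{lemma}

\begin{proof}
Let $A=\Omega_{\mathrm{ev}}(K_N)$. The ring spectrum $MSO\wedge(K_N)_+$ is
complex oriented, and $\pi$ defines a class in its cohomology of $\CP^\infty$.
This class is a power series $1+bT+\cdots\in A[[T]]$. Sums of maps to $K_N$
correspond to products of series, so its $N$th power is one. The multiplicative
group $1+TA[[T]]$ is the additive group of a $\lambda$-ring, the ring of big
Witt vectors, and the coefficient of $T$ is a ring homomorphism to $A$. It
suffices to prove that, in any $\lambda$-ring,
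\[
 p^az=0\quad\Longrightarrow\quad p^{a-m}z^{p^m+p^{m-1}}=0
 \qquad(1\leq m\leq a).
\]

There is a natural operation $\delta$ with $\psi^pz=z^p+p\,\delta z$, and it
satisfies $\delta(pz)=\psi^pz-p^{p-1}z^p$. The second identity, applied to
$p^{a-1}z$, and then the first identity give
\begin{equation}\label{eq:delta}
 p^{a-1}\psi^pz=0,\qquad p^{a+1}\delta z=0.
\end{equation}
Hence $p^{a-1}z^{p+1}=p^{a-1}z(\psi^pz-p\,\delta z)=0$, which is the case $m=1$.
For $m\geq2$, put $e=p^{m-1}+p^{m-2}$ and expand
\[
 p^{a-m}z^{pe}
 =p^{a-m}\sum_{j=0}^e\binom ej(-p\,\delta z)^j(\psi^pz)^{e-j}.
\]
The term $j=0$ vanishes by induction, applied to $\psi^pz$ with $(a-1,m-1)$. For
$0<j<e$, the valuation of $\binom ejp^j$ is at least $m-2-v_p(j)+j\geq m-1$, so
the first equation of \eqref{eq:delta} kills the term. The second equation kills
the term $j=e$, because $e\geq m+1$.
\end{proof}

\section{Least ranks and indices}\label{sec:ranks}

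\begin{proof}[Proof of Theorem B]
For $n\leq2$, trivial gerbes suffice. Let $n\geq3$. For the first two
assertions we may assume $N=p^a$, and then take a disjoint union over the primes
dividing $N$. We apply Proposition~\ref{prop:bordism} to the twisted summand, of
rank $u=r/N$, of a regular bundle of rank $r$.

Let $n=2d$. The pair $(S^2,y)^{d-1}$ has $\tau=N^{1-d}$ and gives
$v_p(r)\geq ad$. This pair is spin, and the argument works for arbitrary $N$, so
it also proves the last assertion. For $p=2$, the pair $(Z_{d-1},x)$ gives
$v_2(r)\geq ad+v_2((d-1)!)$.

Let $n=2d+1$ and $p=2$. The pair $(Z_{d-1},x)\times(S^2,(N/2)y)$ has a bordism
class killed by two, and its invariant is $\frac12\tau(Z_{d-1},x)$. Hence
\[
 v_2(r)\geq ad+v_2((d-1)!)+1=v_2\bigl(r(n,N)\bigr).
\]

Let $n=2d+1$ and let $p$ be odd. Let $m$ be the largest integer in
$\{1,\ldots,a\}$ with $p^m+p^{m-1}\leq d$, or zero if there is none. If $m=0$,
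multiply the example of dimension $2d$ by a circle. Otherwise take $p^{a-m}$
disjoint copies of $(S^2,y)^d$. This pair bounds over $K_N$ by
Lemma~\ref{lem:nilpotence}, and has $\tau=p^{a-m}/N^d$. In both cases
$v_p(r)\geq ad+m$. On the other hand,
\[
 v_p\bigl(r(n,N)\bigr)=ad+\min\{a,v_p((d-1)!)\}.
\]
The minimum is at most $m$ if $d\leq2p$ or $d\geq p^a+p^{a-1}$. One of these
holds unless $p$ is exceptional.
\end{proof}

\begin{proof}[Proof of Corollary C]
Apply Theorem~A with $N=L$, and take unitary frames as in \cite[\S5]{BLI}. Every
prime power dividing $L$ is at most $B$, so the orbifold in Theorem~B has
stabilizers of order at most $B$. An exceptional prime requires $n=2d+1$,
$B\geq9$, and $7\leq d<4B/3$. These imply $15\leq n<3B$.
\end{proof}

\begin{proof}[Proof of Corollary D]
A class of period $N$ is the Bockstein of some $\xi\in H^2(M;\Z/N)$. If $M$ is
spin$^c$, Theorem~A gives a regular bundle of rank $N^d$ on its gerbe, and hence
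a twisted bundle of rank $N^{d-1}$. In the connected spin example of Theorem~B,
the period divides $N$ and the index is divisible by $N^{d-1}$. The bound just
proved then forces period $N$ and index $N^{d-1}$. This proves (i).

For (ii), take $n=2d-1$ in Proposition~\ref{prop:skeleton}. The period is $N$,
because $H^3(K_N;\Z)=\Z/N$ injects into the cohomology of the skeleton. The index
is divisible by $N^{d-1}((d-1)!)_N$, and it divides this number by
Theorem~\ref{thm:cellular} or \cite[Theorem~A]{AW}.
\end{proof}

\begin{remark}\label{rem:open}
At an exceptional prime, Theorems~A and~B place the exponent of $p$ in the least
rank between
\[
 ad+\max\{m:p^m+p^{m-1}\leq d\}\qquad\text{and}\qquad
 ad+\min\{a,v_p((d-1)!)\}.
\]
The first case left open is $n=15$ and $N=9$, where the least rank is $3^{15}$
or $3^{16}$.
\end{remark}

\end{document}
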